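\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BV}{\mathbb{V}}
\newcommand{\BX}{\mathbb{X}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\bE}{\bar{\mathbb{E}}}
\newcommand{\cE}{\bar{\mathcal{E}}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\wt}{\mathfrak{m}}
\newcommand{\Fb}{\breve F}
\newcommand{\red}{\mathrm{red}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\pDen}{\partial\mathrm{Den}}
\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Pint}{Pint}
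\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\title{Kudla--Rapoport cycles and the Lang map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the local Kudla--Rapoport conjecture, a theorem of Li and Zhang, in every rank and over every $p$-adic field with $p$ odd. The primitive parts of the two sides satisfy the same finite recursion. On the geometric side the recursion comes from the Lang map of a vector bundle, and on the analytic side from a Gauss sum. The proof does not use the Tate conjecture for Deligne--Lusztig varieties, any intersection computation in rank three, or the functional equation of local densities.
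\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Kudla's arithmetic Siegel--Weil formula \cite{Kud} expresses intersection numbers of special divisors on integral models of Shimura varieties through central derivatives of Eisenstein series. For unitary groups, Kudla and Rapoport \cite{KR1,KR2} reduced its nonsingular terms at a good inert prime to a conjectural identity on a Rapoport--Zink space. They proved this identity for zero-dimensional intersections, and Terstiege \cite{Ter} proved it in rank three. The general case is the main theorem of Li and Zhang \cite{LZ}.

The proof in \cite{LZ} has three substantial parts. The horizontal components of a special cycle are identified with quasi-canonical liftings. The vertical components are reduced to Terstiege's computations by means of the Tate conjecture for certain Deligne--Lusztig varieties, which is deduced from work of Lusztig. Finally, local densities are studied as functions with logarithmic singularities, using their functional equation and their Fourier transforms. This method has since been streamlined and adapted to other Rapoport--Zink spaces \cite{LZ2,LL,HLSY,CHZ,HZ}. Luo \cite{Luo} gave a global proof, valid for all maximal parahoric levels, which rests on the modularity of generating series of special divisors.

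The purpose of this paper is to give a local proof that needs none of these tools.

\subsection{The local Kudla--Rapoport conjecture}
Let $F/F_0$ be an unramified quadratic extension of finite extensions of $\mathbb{Q}_p$, with $p$ odd. Write $k_F/k$ for the residue fields, $q=\#k$, and $\varpi$ for a uniformizer of $F_0$. Let $W$ be the ring of integers of the completed maximal unramified extension $\Fb$ of $F$.

Let $\CN=\CN_n$ be the unitary Rapoport--Zink space of signature $(1,n-1)$ over $\Spf W$, and $\BV=\BV_n$ its nonsplit hermitian space of dimension $n$. Each nonzero $x\in\BV$ defines a divisor $\CZ(x)\subset\CN$ (\S\ref{ss:RZ}). To an $O_F$-lattice $L\subset\BV$ with basis $x_1,\dots,x_n$ one attaches the integer
\[
\Int(L)=\chi\bigl(\CN,\CO_{\CZ(x_1)}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\CO_{\CZ(x_n)}\bigr).
\]
One also has the normalized local Siegel series $\Den(X,L)$ (\S\ref{s:den}), and one puts
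\[
\pDen(L)=-\frac{d}{dX}\Big|_{X=1}\Den(X,L).
\]

\begin{theorem}[Li--Zhang]\label{thm:main}
For every $O_F$-lattice $L\subset\BV$ of rank $n$ we have $\Int(L)=\pDen(L)$.
\end{theorem}

We refer to \cite{LZ} for the global consequences of this identity.

\subsection{Strategy of the proof}\label{ss:strategy}
Define the \emph{primitive intersection number} $\Pint(L)$ to be zero if $L$ is not integral, and recursively by
\begin{equation}\label{eq:Pint}
\Int(L)=\sum_{L'\supseteq L}\Pint(L')
\end{equation}
otherwise. The analytic side has an expansion of the same shape, with an explicit weight $\wt(L')$ in place of $\Pint(L')$. So the theorem says that $\Pint=\wt$.

Let $n\ge3$. Let $M$ be a nondegenerate lattice of rank $n-1$ with $(M,M)\subset\varpi O_F$, and let $x\perp M$ be nonzero with $(x,x)\in\varpi O_F$. We show that both $\phi=\Pint$ and $\phi=\wt$ satisfy
\begin{equation}\label{eq:rec}
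\sum_{u\in M_F/M}\phi\bigl(M+\pair{u+x}\bigr)=0 .
\end{equation}
This finite relation determines $\phi$ from its values in rank at most two. For $\wt$ it is a Gauss sum identity. For $\Pint$ the horizontal components do not contribute to it, so for $n\geq 3$ we never have to identify them.

The new step is the treatment of the vertical components (Lemma \ref{lem:lang}). On a vertical subvariety $S$, the special divisors are cut out by a single divisor on a Lang covering $G$ of a vector bundle over $S$. They are its pullbacks along the sections of $G$ above zero. A suitable linear form gives an intermediate Artin--Schreier covering, which is again a bundle of affine spaces over $S$. All sections of such a bundle have the same effect on $K$-theory, and this is exactly the relation that we need.

Several ideas come from earlier work. Fixing a lattice of corank one, separating horizontal from vertical components, and the order of the final induction are from \cite{LZ}. So are the statements and the main ideas of Lemmas \ref{lem:special} and \ref{lem:generic}. Integrating along the hyperplane $M_F$ and passing to primitive parts are from \cite{LZ2,HLSY}. The closest precedent is the work of He, Li, Shi and Yang \cite{HLSY} on the ramified case, where invariance under translation by a vertex lattice suffices to avoid the Tate conjecture. Their observation is the first case in the proof of Theorem \ref{thm:vertical}; it does not suffice here (Remark \ref{rem:mod}). Describing special cycles by Frobenius fixed points, and studying them by Artin--Schreier coverings, is familiar over function fields from Feng, Yun and Zhang \cite{FYZ1,FYZ2}. Other sources are named where they are used.

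No result of \cite{LZ} is assumed. Beyond the construction of $\CN$ and its divisors, the inputs are Dieudonn\'e and Grothendieck--Messing theory, Gross's theorem on the canonical lifting, the isogeny theorem for isoclinic $p$-divisible groups over $\bar k[[t]]$, and the homotopy invariance of $K_0'$.

\subsection{The structure of the paper}
Sections \ref{s:KR} and \ref{s:den} recall the two sides of the identity, with proofs of the facts that we use. Section \ref{s:hor} treats horizontal components and the case $n\le2$, and \S\ref{s:ver} treats vertical components. The recursion is proved in \S\S\ref{s:geo}--\ref{s:ana}, and the theorem in \S\ref{s:proof}.

\subsection{Notation on hermitian lattices}
Hermitian forms are linear in the first variable, and $\val(x)$ is the valuation of $(x,x)$. We write $\pair{\cdots}$ for the $O_F$-span, $L_F=L\otimes F$, $L_W=L\otimes_{O_F}W$, and $L^\vee\subset L_F$ for the dual of a nondegenerate lattice $L$. The lattice $L$ is \emph{integral} if $L\subset L^\vee$. It then has an orthogonal basis with valuations $0\le a_1\le\dots\le a_n$, its \emph{fundamental invariants}, and $\val(L)=\sum a_i$. The \emph{type} $t(L)$ is the number of nonzero $a_i$, that is, the dimension of the radical of $L/\varpi L$. A \emph{vertex lattice} is a lattice $\Lambda$ of full rank in $\BV$ with $\varpi\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$.

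Since $\BV$ is nonsplit, an integral lattice $L\subset \BV$ of full rank has odd valuation, so $t(L)\ge1$. We put
\[
\wt(L)=\prod_{i=1}^{t(L)-1}\bigl(1-(-q)^i\bigr),
\]
and $\wt(L)=0$ if $L$ is not integral.

\section{Kudla--Rapoport cycles}\label{s:KR}

\subsection{The space $\CN$ and the cycles $\CZ(L)$}\label{ss:RZ}
Over a $W$-scheme on which $\varpi$ is locally nilpotent, consider triples $(X,\iota,\lambda)$. Here $X$ is a strict formal $O_{F_0}$-module of dimension $n$ and relative height $2n$, $\iota$ is an $O_F$-action of signature $(1,n-1)$, and $\lambda$ is a principal polarization whose Rosati involution is conjugation on $O_F$. Fix a supersingular triple $\BX$ over $\bar k$. The formal scheme $\CN$ classifies triples together with a quasi-isogeny of height zero to $\BX$ modulo $\varpi$, compatible with $\iota$ and $\lambda$. It is locally formally of finite type and formally smooth of relative dimension $n-1$ over $W$ \cite{RZ,Mih}. In particular $\CN_1=\Spf W$.

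Let $\bE$ be the triple of signature $(0,1)$ over $\bar k$, and $\cE$ its canonical lifting to $W$. Then $\BV=\Hom_{O_F}(\bE,\BX)\otimes\mathbb{Q}$, with the form $(x,y)=y^*\circ x$, where $y^*$ is the adjoint of $y$ for the polarizations. For a subset $L\subset\BV$, the closed formal subscheme $\CZ(L)\subset\CN$ is the locus where all $x\in L$ lift to homomorphisms $\cE\to X$. It is empty unless $(L,L)\subset O_F$. For $x\neq0$, the locus $\CZ(x)$ is a Cartier divisor \cite[Proposition 3.5]{KR1}, and we denote its ideal by $\CI_x$. These facts are part of the formulation of Theorem \ref{thm:main}.

\subsection{First order deformations}\label{ss:GM}
We use covariant Dieudonn\'e theory and Grothendieck--Messing theory relative to $O_{F_0}$ \cite{Mes,Fal,ACZ}. Along a thickening with nilpotent divided powers, such as a square-zero thickening, the lifts of $X$ correspond to the lifts of the Hodge filtration in the crystal $\BD(X)$. A homomorphism lifts if and only if it respects the lifted filtrations.

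The action of $O_F$ gives $\BD(X)=\BD_0\oplus\BD_1$, where $O_F$ acts on $\BD_0$ through the structure map. On $\CN$ we get an exact sequence of vector bundles
\[
0\to\CH\to\CD\to\CL\to0,\qquad \CD=\BD_0,\quad \CL=(\Lie X)_0,
\]
of ranks $n-1$, $n$ and $1$. The Hodge filtration in $\BD_1$ is the annihilator of $\CH$ under $\lambda$. So the lifts of $(X,\iota,\lambda)$ correspond to the lifts of the hyperplane $\CH$. For $\cE$, the Hodge filtration is all of $\BD_0(\cE)=W\mathbf 1$. In particular, on $\CZ(y)$ the adjoint of $y$ gives a linear form $y^*:\CD\to\CO$.

\begin{lemma}\label{lem:obs}
Let $Z\subset Z'$ be closed formal subschemes of $\CN$, with $Z$ defined in $Z'$ by an ideal of square zero. To each $x\in\BV$ with $Z\subset\CZ(x)$ there is attached a section $\tilde x$ of $\CD|_{Z'}$, which is $O_F$-linear in $x$, such that:
\begin{enumerate}
\item $\CZ(x)\cap Z'$ is the zero locus of the image of $\tilde x$ in $\CL$;
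\item if $Z'\subset\CZ(y)$, then $y^*(\tilde x)=(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluate on $Z'$ the map of crystals defined by $x$ over $Z$, and let $\tilde x$ be the image of $\mathbf 1$. Then $x$ lifts to a closed formal subscheme between $Z$ and $Z'$ exactly when $\tilde x$ lies in $\CH$ there. This is (i), and (ii) is the functoriality of the crystal.
\end{proof}

\begin{corollary}\label{cor:conormal}
For $x\ne0$ we have $\CI_x|_{\CZ(x)}\simeq\CL^{-1}|_{\CZ(x)}$ and $\CI_{\varpi x}+\CI_x^2=\varpi\CI_x+\CI_x^2$.
\end{corollary}

\begin{proof}
Let $Z$ and $Z'$ be defined by $\CI_x$ and $\CI_x^2$. By (i), $\tilde x$ gives a surjection of line bundles $\CL^{-1}|_Z\to\CI_x/\CI_x^2$. For the second assertion apply (i) to $\varpi x$, whose section is $\varpi\tilde x$.
\end{proof}

\subsection{Arithmetic intersection numbers}\label{ss:int}
If $L=\pair{x_1,\dots,x_n}$ has rank $n$, then $\CZ(L)$ is a projective scheme killed by a power of $\varpi$. Indeed, on $\CZ(L)$ the $n$ sections $\tilde x_i$ lie in the bundle $\CH$ of rank $n-1$, so $\det((x_i,x_j))$ vanishes there by Lemma \ref{lem:obs}(ii). Moreover $X$ is the quotient of $\cE^n$ by a finite locally free subgroup of fixed order, so $\CZ(L)$ is closed in a Grassmannian, as in \cite[2.22]{RZ}.

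Let $M=\pair{x_1,\dots,x_{n-1}}$. For a coherent sheaf $\CF$ on $\CZ(M)$ and $y\in\BV\setminus M_F$, put
\[
\Int_\CF(y)=\chi\bigl(\CN,\CF\otimes^{\mathbb L}\CO_{\CZ(y)}\bigr)=\chi\bigl(\CN,[\CI_y\otimes\CF\to\CF]\bigr).
\]
This is finite and additive in $\CF$. If $\CT_i$ are the homology sheaves of $\CO_{\CZ(x_1)}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\CO_{\CZ(x_{n-1})}$, then
\begin{equation}\label{eq:Tor}
\Int(M+\pair y)=\sum_i(-1)^i\Int_{\CT_i}(y).
\end{equation}

\begin{lemma}[Howard \cite{How}]\label{lem:inv}
The number $\Int_\CF(y)$ depends only on $\CF$ and $M+\pair y$. The number $\Int(L)$ does not depend on the basis of $L$.
\end{lemma}

\begin{proof}
By Corollary \ref{cor:conormal}, the map $\CI_y\otimes\CF\to\CF$ has cokernel $\CF/\CI_y\CF$ and kernel $\CL^{-1}\otimes\CF[\CI_y]$, where $\CF[\CI_y]$ is the subsheaf killed by $\CI_y$. Both depend only on $\CZ(M)\cap\CZ(y)=\CZ(M+\pair y)$. By \eqref{eq:Tor}, $\Int(L)$ is therefore unchanged by elementary operations on the basis.
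\end{proof}

\subsection{Cancellation}
Let $n\geq 2$ and $\val(e)=0$. On $\CZ(e)$ the idempotent $(e,e)^{-1}e\circ e^*$ splits off a factor $\cE$ from $X$. This identifies $\CZ(e)$ with $\CN_{n-1}$ and $e^\perp$ with $\BV_{n-1}$. For nonzero $x\perp e$, it identifies $\CZ(x)\cap\CZ(e)$ with the divisor of $x$ on $\CN_{n-1}$. So $\Int(L\oplus\pair e)=\Int(L)$ for lattices $L$ of full rank in $e^\perp$. Every integral lattice containing $e$ splits off $\pair e$ orthogonally. Hence
\begin{equation}\label{eq:cancel}
\Pint(L\oplus\pair e)=\Pint(L),\qquad \wt(L\oplus\pair e)=\wt(L).
\end{equation}

\subsection{Points and vertex lattices}
Let $\tau$ be the automorphism of $\BV\otimes_F\Fb$ induced by the Frobenius of $\Fb/F$. For $x\in\BV$, extend $(\cdot,x)$ to an $\Fb$-linear form on this space.

\begin{lemma}\label{lem:points}
Each $z\in\CN(\bar k)$ determines $W$-lattices $A,B\subset\BV\otimes_F\Fb$ with the following properties.
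\begin{enumerate}
\item Both $B$ and $\tau B$ are sublattices of colength one in $A$, and the volume of $A$ is independent of $z$.
\item For $x\in\BV$, we have $z\in\CZ(x)\iff x\in B\iff(A,x)\subset W$.
\item The fibers of $\CD$ and $\CH$ at $z$ are $A/\varpi A$ and $B/\varpi A$. If $z\in\CZ(x)$, then $x^*$ is the reduction of $(\cdot,x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual dictionary of \cite{Vol} and \cite[\S3]{KR1}. Let $D=D_0\oplus D_1$ be the Dieudonn\'e module at $z$, with operators $\mathsf F,\mathsf V$, viewed inside the isocrystal of $\BX$. The operator $\mathsf F\mathsf V^{-1}$ has slope zero. Choose $\mathbf 1$ to be fixed by it. Then $x\mapsto x(\mathbf 1)$ identifies $\BV\otimes_F\Fb$ with $D_0[1/\varpi]$, and $\tau$ with $\mathsf F\mathsf V^{-1}$.

Put $A=D_0$ and $B=\mathsf VD_1$, so that (iii) holds and $\tau B=\mathsf FD_1\subset A$. Part (i) follows from the signature condition, the height zero condition, and the fact that $\tau$ preserves volumes. The Dieudonn\'e module of $\bE$ is $W\mathbf 1\oplus W\mathsf V^{-1}\mathbf 1$. So $x$ is a homomorphism if and only if $x\in B$, and $x^*$ is one if and only if $(A,x)\subset W$. These two conditions are equivalent because the polarizations are principal.
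\end{proof}

\begin{lemma}[Vollaard \cite{Vol}]\label{lem:vertex}
For $z\in\CN(\bar k)$, the set $\Lambda_z=\{x\in\BV:z\in\CZ(x)\}$ is a vertex lattice.
\end{lemma}

\begin{proof}
Put $A_{-1}=B$ and $A_i=A+\tau A+\dots+\tau^iA$ for $i\geq 0$. These lie in a fixed $\tau$-stable lattice, so there is a least $d\ge0$ with $\tau A_d=A_d$. By Lemma \ref{lem:points}(i), both $A_{i-1}$ and $\tau A_{i-1}$ have colength at most one in $A_i$. For $0\le i<d$ the lattices $A_i$ and $\tau A_i$ are distinct and have the same volume, so $A_i\cap\tau A_i=\tau A_{i-1}$. Thus a $\tau$-stable lattice contained in $A_i$ is contained in $A_{i-1}$. Starting from $\varpi A_d\subset A_{d-1}$, we get $\varpi A_d\subset B$.

Write $A_d=\Gamma_W$ with $\Gamma\subset\BV$. Lemma \ref{lem:points}(ii) gives $\Lambda_z=B\cap\BV=\Gamma^\vee$, and hence $\varpi\Gamma\subset\Gamma^\vee\subset\Gamma$.
\end{proof}

\section{Local densities}\label{s:den}

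\subsection{The local Siegel series}
Let $L$ be a nondegenerate hermitian lattice of rank $n$, and $H_m$ the self-dual lattice of rank $m\ge n$. The local density is
\[
\Den(H_m,L)=\lim_{N\to\infty}q^{-Nn(2m-n)}\,\#\{\text{form-preserving linear maps }L/\varpi^N\to H_m/\varpi^N\},
\]
understood to be zero if $L$ is not integral. The polynomial $\Den(X,L)$ is characterized by
\[
\Den((-q)^{-s},L)=\Den(H_{n+s},L)/\Den(H_{n+s},H_n),\qquad s\ge0.
\]

\subsection{The formula of Cho and Yamauchi}
The following formula is due to Cho and Yamauchi \cite{CY} for quadratic forms, and was stated for hermitian forms in \cite{LZ}. The method goes back to Kitaoka \cite{Kit}.

\begin{proposition}\label{prop:CY}
With $L'$ running over the integral lattices containing $L$,
\[
\Den(X,L)=\sum_{L'}X^{2\,\mathrm{length}_{O_F}(L'/L)}\prod_{i=0}^{t(L')-1}\bigl(1-(-q)^iX\bigr).
\]
In particular, $\pDen(L)=\sum_{L'\supseteq L}\wt(L')$ for $L\subset\BV$.
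\end{proposition}

\begin{proof}
We may assume that $L$ is integral, with form $h$. Let $m=n+s$, and let $\mu:\Hom(L,H_m)\to\Herm(L)$ send a map to the form that it induces. Give both groups volume one, and put $U=h+\varpi^N\Herm(L)$. Then $\Den(H_m,L)$ is the limit of $\vol(\mu^{-1}U)/\vol(U)$. For large $N$, all forms in $U$ are nondegenerate, give the same $L^\vee$, and agree modulo $\varpi$ on $L^\vee$. So for $\varphi\in\mu^{-1}U$, the lattice $L'=\{v\in L_F:\varphi(v)\in H_m\}$ is integral for $h$. We partition $\mu^{-1}U$ according to $L'$.

The maps with a given $L'$ are those in $\Hom(L',H_m)$ that are injective modulo $\varpi$. On these, $\mu$ is smooth as a map to $\Herm(L')$: its differential $\eta\mapsto\varphi^*\eta+\eta^*\varphi$ is onto because $\varphi^*$ is onto. If $l$ is the length of $L'/L$, then $\Hom(L',H_m)$ and $\Herm(L')$ have volumes $q^{-2ml}$ and $q^{-2nl}$. By Hensel's lemma, $L'$ contributes
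\[
q^{-2sl}\,q^{-n(2m-n)}\,\#\{\text{isometric injections }L'/\varpi\to H_m/\varpi\}.
\]

A nondegenerate hermitian space of dimension $j$ over $k_F$ has $q^{2j-1}(1-(-q)^{-j})$ vectors of norm one, and $q^{2j-1}(1-(-q)^{-j})(1-(-q)^{1-j})$ nonzero isotropic vectors. Let $a=t(L')$. Choose first the images of $n-a$ orthonormal vectors, and then those of a basis of the radical. After $j$ vectors of the radical, the next image is one of the $q^{2j}$ lifts of a nonzero isotropic vector in a space of dimension $m-n+a-2j$. So the number of injections is
\[
q^{n(2m-n)}\prod_{i=0}^{n+a-1}\bigl(1-(-q)^{i-m}\bigr).
\]
Dividing by the result for $L=H_n$ gives the formula at $X=(-q)^{-s}$. If $L\subset\BV$, then every term has the factor $1-X$, which gives the last assertion.
\end{proof}

\section{Horizontal components of Kudla--Rapoport cycles}\label{s:hor}

In \S\S\ref{ss:special}--\ref{ss:generic}, let $n\geq 2$ and let $M\subset\BV$ be a nondegenerate integral lattice with basis $x_1,\dots,x_{n-1}$.

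\subsection{The special fiber}\label{ss:special}

\begin{lemma}\label{lem:special}
The scheme $\CZ(M)^\red$ is a finite union of schemes $\CZ(\Lambda)^\red$ with $\Lambda$ a vertex lattice. The element $\varpi$ generates an ideal of definition of $\CZ(M)$.
\end{lemma}

\begin{proof}
Let $\Lambda\supset M$ be a vertex lattice and $v\in\Lambda^\vee$. The component of $v$ in $M_F$ lies in $M^\vee$, and $\val(v)\ge-1$. So the component of $v$ in the line $M_F^\perp$ is bounded as well. Hence all such $\Lambda^\vee$ lie in one lattice $\Xi$, and $\Xi^\vee\subset\Lambda\subset\Xi$. With Lemma \ref{lem:vertex}, this gives the first assertion. In particular $\CZ(M)$ is noetherian.

Suppose that the ideal of $\CN^\red$ is not nilpotent on $\CZ(M)\otimes_W\bar k$. Then it is nonzero in a one-dimensional integral quotient of some completed local ring. Normalizing, we get a map $\Spf\bar k[[t]]\to\CZ(M)$ that does not factor through $\CN^\red$. Let $X$ be the corresponding $p$-divisible group over $\bar k[[t]]$.

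The $x_i$ and $x_i^*$ give maps $\bE^{n-1}\to X\to\bE^{n-1}$ whose composite is an isogeny. So each geometric fiber of $X$ is $O_F$-linearly isogenous to $\bE^{n-1}\times X'$, where $X'$ has dimension one and absolute height $[F:\mathbb{Q}_p]$. Since $F$ acts on $X'$, it is isoclinic, with the same slope as $\bE$. Thus $X$ is isoclinic.

An isoclinic $p$-divisible group over $\bar k[[t]]$ is isogenous to a constant one \cite[Proposition 3.1]{OZ}. So the framing at $t=0$ extends to a quasi-isogeny $X\to\BX$ over $\Spec\bar k[[t]]$. By rigidity, this is compatible with $\iota$ and $\lambda$, and it induces the given framing modulo every power of $t$. Our map therefore extends to the reduced scheme $\Spec\bar k[[t]]$, and so it factors through $\CN^\red$. This is a contradiction.
\end{proof}

\subsection{The generic fiber}\label{ss:generic}
By Lemma \ref{lem:special}, the generic fiber of $\CZ(M)$ is a quasi-compact rigid space over $\Fb$. A point $\xi$ of it, with residue field $K$, gives a finite map $\Spf O_K\to\CZ(M)$ and a $p$-divisible group $X_\xi$ over $O_K$. Put
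\[
M_\xi=\{u\in M_F:\xi\in\CZ(u)(O_K)\},\qquad T_\xi=\Hom_{O_F}(T_p\cE,T_pX_\xi).
\]
Then $M_\xi$ is an integral lattice containing $M$. The principal polarizations make $T_\xi$ a self-dual hermitian lattice of rank $n$, and $M_F$ embeds isometrically in $T_{\xi,F}$. A homomorphism over $O_K$ that is divisible by $\varpi$ on Tate modules kills the $\varpi$-torsion, by flatness, and so is divisible by $\varpi$. Therefore
\begin{equation}\label{eq:sat}
M_\xi=M_F\cap T_\xi .
\end{equation}

\begin{lemma}\label{lem:generic}
The generic fiber of $\CZ(M)$ is finite and reduced, and $t(M_\xi)\le1$ at each of its points.
\end{lemma}

\begin{proof}
Over $O_K$ the sections $\tilde x_i$ of $\CH$ satisfy $x_j^*(\tilde x_i)=(x_i,x_j)$, so they span $\CH\otimes K$. After scaling, a tangent vector at $\xi$ is a deformation of $\xi$ to $O_K[\epsilon]$ inside $\CZ(M)$. By \S\ref{ss:GM}, this is a linear map $\CH\to\CL$ over $O_K$ that kills all $\tilde x_i$. So all tangent spaces vanish, which gives the first assertion. By \eqref{eq:sat}, $M_\xi/\varpi M_\xi$ is a hyperplane in the nondegenerate space $T_\xi/\varpi T_\xi$, so its radical has dimension at most one.
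\end{proof}

We write $\Int_\xi$ and $\Int_S$ for $\Int_\CF$ when $\CF$ is, respectively, the direct image of $O_K$ and the structure sheaf of a closed subscheme $S$.

\begin{corollary}\label{cor:decomp}
There are finitely many integers $c_j$, vertex lattices $\Lambda_j\supset M$ and integral closed subschemes $S_j\subset\CZ(\Lambda_j)$ such that
\[
\Int(M+\pair y)=\sum_\xi\Int_\xi(y)+\sum_jc_j\Int_{S_j}(y)\qquad\text{for all }y\in\BV\setminus M_F,
\]
where $\xi$ runs over the generic fiber of $\CZ(M)$.
\end{corollary}

\begin{proof}
We use \eqref{eq:Tor}. The local ring of the generic fiber of $\CN$ at $\xi$ is regular of dimension $n-1$. By Lemma \ref{lem:generic}, the equations of the $n-1$ divisors $\CZ(x_i)$ generate its maximal ideal, so they form a regular sequence. Hence a power of $\varpi$ kills $\CT_i$ for $i>0$. It also kills the kernel and cokernel of $\CT_0=\CO_{\CZ(M)}\to\bigoplus_\xi\xi_*O_K$. By Lemma \ref{lem:special}, each of these torsion sheaves has a finite filtration whose quotients are coherent sheaves on $\CZ(M)^\red$. The Grothendieck group of the latter is generated by the $\CO_S$ with $S$ integral, and each such $S$ lies in some $\CZ(\Lambda)$.
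\end{proof}

\subsection{The case $n\le2$}
Gross's theorem \cite[Proposition 3.3]{Gro} says that the endomorphism ring of $\cE$ over $W/\varpi^j$, as a formal $O_{F_0}$-module, is $O_F+\varpi^{j-1}O_D$. Here $O_D$ is the maximal order of the quaternion division algebra over $F_0$. It follows that
\begin{equation}\label{eq:gross}
\CZ(x)=\Spec W/\varpi^{(\val(x)+1)/2}\qquad\text{for nonzero }x\in\BV_1\text{ with }\val(x)\ge-1 .
\end{equation}
The next proposition is due to Kudla and Rapoport \cite{KR1} when $F_0=\mathbb{Q}_p$. The divisors $g_a=0$ in the proof are their quasi-canonical divisors.

\begin{proposition}\label{prop:base}
Theorem \ref{thm:main} holds for $n\le2$.
\end{proposition}

\begin{proof}
We may assume that $L$ is integral. For $n=1$ both sides equal $(\val(L)+1)/2$, by \eqref{eq:gross} and Proposition \ref{prop:CY}.

Let $n=2$. Choose an orthogonal basis $y_0,y_1$ of $\BV$ with $\val(y_i)=i$, and define $y_a$ for all $a\in\mathbb{Z}$ by $y_{a+2}=\varpi y_a$. We can make this choice so that $L=\pair{y_{a_1},y_{a_2}}$. The vectors of integral norm form the lattice $\pair{y_0,y_1}$, and this is the only vertex lattice. By Lemma \ref{lem:vertex}, all points of $\CN_2$ lie on $\CZ(y_0)\simeq\Spf W$. So $\CN_2=\Spf W[[t]]$, where $t$ is an equation of $\CZ(y_0)$.

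\emph{Equations.} Let $f_a$ be an equation of $\CZ(y_a)$, with $f_0=t$ and $f_a=1$ for $a<0$. Put $g_a=f_a/f_{a-2}$. Corollary \ref{cor:conormal} gives
\begin{equation}\label{eq:diff}
(g_a,f_{a-2})=(\varpi,f_{a-2}).
\end{equation}
For $a\ge1$ the constant term of $g_a$ has valuation one. This follows from \eqref{eq:diff} if $a$ is even, and from \eqref{eq:gross} on $\CZ(y_0)$ if $a$ is odd. Also $\varpi\nmid g_a$, by Lemma \ref{lem:special}. So $g_a$ is a unit times an Eisenstein polynomial, of some degree $d_a\geq 1$. By \eqref{eq:diff}, $d_a$ is the number of geometric points of the generic fiber of $\CZ(y_a)$ that do not lie on $\CZ(y_{a-2})$. Put $d_0=1$.

\emph{Degrees.} We claim that $d_a=q^{a-1}(q+1)$ for $a\ge1$. Write $y=y_a$, and let $\xi,\xi'\in\CZ(y)(O_K)$. The framings give a quasi-isogeny $X_\xi\to X_{\xi'}$ modulo $\varpi$, compatible with $\iota$, $\lambda$ and $y$. On both sides $\tilde y$ spans $\CH\otimes K$. So the quasi-isogeny respects the Hodge filtrations, and it lifts to $O_K$ by Grothendieck--Messing theory. Thus $T_{\xi'}$ is a self-dual lattice in $T_{\xi,F}$ containing $y$. Conversely, after enlarging $K$, such a lattice defines a principally polarized group isogenous to $X_\xi$, and so a unique point $\xi'$. Here strictness and the signature are inherited from $\Lie X_\xi\otimes K$. By \eqref{eq:sat}, $d_a$ is the number of self-dual lattices $T\subset T_{\xi,F}$ in which $y$ is primitive.

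Choose $y'\perp y$ in $T_{\xi,F}$ with $(y',y')=-(y,y)$. The projection of such a $T$ to $Fy$ is $\pair{\varpi^{-a}y}$, and comparing discriminants gives $T\cap Fy'=\pair{y'}$. So these lattices are the $\pair{y',\varpi^{-a}(y+cy')}$ with $c\in O_F/\varpi^a$ of norm one. There are $q^{a-1}(q+1)$ such $c$.

\emph{Comparison.} Let $0\le a<b$. Since $d_a<d_b$, the image of $g_b$ in the discrete valuation ring $W[[t]]/(g_a)$ is a unit times $\varpi$. So $W[[t]]/(g_a,g_b)$ has length $d_a$. Hence $\Int(L)=\sum d_{\min(a,b)}$, the sum being over $0\le a\le a_1$ and $0\le b\le a_2$ with $a\equiv a_1$ and $b\equiv a_2$ modulo $2$.

By Proposition \ref{prop:CY}, it remains to show the following for $0\leq a<b$ of opposite parity: the sum of $\wt(L')$, over the lattices $L'$ in which $y_a$ and $y_b$ are both primitive, is $d_a$. These lattices are
\[
\pair{y_b,\ \varpi^{-j}(y_a+cy_b)},\qquad j\ge0,\quad c\in(O_F/\varpi^j)^\times ,
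\]
and $q^{2J}$ of them have $j\le J$. The weight is $q+1$ if $2j<a$, it is $1$ if $2j=a$, and it is $0$ if $2j>a$. The sum is therefore $1$ for $a=0$, $(q+1)q^{a-1}$ for odd $a$, and $(q+1)q^{a-2}+q^a-q^{a-2}$ for even $a\ge2$. In each case it equals $d_a$.
\end{proof}

\section{Vertical components of Kudla--Rapoport cycles}\label{s:ver}

\subsection{The Lang map}
Let $S$ be an integral projective $\bar k$-scheme and $V$ a finite-dimensional $k_F$-vector space. We identify vector bundles on $S$ with their total spaces. On the trivial bundle $V_S=V\otimes_{k_F}\CO_S$, let $\tau$ be the $S$-endomorphism that raises the coordinates in a basis of $V$ to the power $q^2$. Suppose that we are given subbundles
\[
\CB\subset\CA\subset V_S\quad\text{with $\CA/\CB$ of rank one and }\tau(\CB)\subset\CA .
\]
For $v\in V$, let $Z_v\subset S$ be the closed subscheme where the constant section $v$ lies in $\CB$. Let $\CJ_v$ be the ideal of $Z_v$ if $Z_v\ne S$, and let $\CJ_v=(\CA/\CB)^{-1}$ if $Z_v=S$.

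\begin{lemma}\label{lem:lang}
Let $\ell:V\to k_F$ be a linear form that is nonzero on every fiber of $\CA$. Then
\[
\sum_{v\in V,\ \ell(v)=c}\chi(S,\CJ_v)
\]
is independent of $c\in k_F$.
\end{lemma}

\begin{proof}
The Lang map $\wp=1-\tau:V_S\to V_S$ is finite \'etale with kernel $V$, and its differential is the identity. So $G=\wp^{-1}(\CA)$ is smooth over $S$, and its relative tangent bundle is the pullback of $\CA$. It contains the constant sections $v\in V$, and it contains $\CB$ because $\tau(\CB)\subset\CA$. Thus $\CB$ is a Cartier divisor on $G$, whose normal bundle is the pullback of $\CA/\CB$. Let $\CJ=\CO_G(-\CB)$. In both cases of the definition of $\CJ_v$, we have
\[
\CJ_v\simeq v^*\CJ .
\]

Now consider the Artin--Schreier covering
\[
G'=\{(w,c)\in\CA\times\mathbb{A}^1:\ell(w)=c-c^{q^2}\}
\]
of $\CA$. The map $\pi=(\wp,\ell):G\to G'$ is finite \'etale, since $G$ and $G'$ are both finite \'etale over $\CA$. For $c\in k_F$, let $s_c=(0,c):S\to G'$. The preimage of this section in $G$ is the disjoint union of the constant sections $v$ with $\ell(v)=c$. So the vector bundle $\pi_*\CJ$ satisfies
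\[
s_c^*\,\pi_*\CJ\simeq\bigoplus_{\ell(v)=c}\CJ_v .
\]

Locally on $S$, the form $\ell$ is one of the coordinates of $\CA$, and the equation of $G'$ expresses this coordinate in terms of $c$. Hence $\mathrm{pr}:G'\to S$ is locally an affine space over $S$. By homotopy invariance \cite[\S7, Proposition 4.1]{Qui}, the map $\mathrm{pr}^*:K_0'(S)\to K_0'(G')$ of Grothendieck groups of coherent sheaves is an isomorphism. Each $s_c$ is a regular immersion, and the derived pullback $s_c^*$ is inverse to $\mathrm{pr}^*$. So the class of $s_c^*\pi_*\CJ$ does not depend on $c$.
\end{proof}

\subsection{Special divisors on a vertical subvariety}
Let $\Lambda$ be a vertex lattice, $V=\Lambda^\vee/\Lambda$, and $S\subset\CZ(\Lambda)$ an integral closed subscheme. By \S\ref{ss:int}, $S$ is projective over $\bar k$. Write $\bar y\in V$ for the class of $y\in\Lambda^\vee$. Let $x_1,\dots,x_n$ be a basis of $\Lambda$ and $x_1',\dots,x_n'$ the dual basis of $\Lambda^\vee$. Define
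\[
\gamma:\CD|_S\to V_S,\qquad \gamma(w)=\sum_ix_i^*(w)\,\bar x_i' .
\]
At $z\in S(\bar k)$, Lemma \ref{lem:points} gives $\Lambda_W\subset B\subset A\subset\Lambda_W^\vee$, and $\gamma$ is the natural map $A/\varpi A\to\Lambda_W^\vee/\Lambda_W$. So $\gamma$ and $\gamma|_\CH$ have constant rank. As $S$ is reduced,
\[
\CA=\gamma(\CD)\quad\text{and}\quad\CB=\gamma(\CH)
\]
are subbundles of $V_S$, with fibers $A/\Lambda_W$ and $B/\Lambda_W$, and $\gamma$ induces $\CL|_S\simeq\CA/\CB$. The inclusion $\tau(\CB)\subset\CA$ can be checked on $\bar k$-points, where it follows from $\tau B\subset A$. We are thus in the setting of Lemma \ref{lem:lang}.

\begin{lemma}\label{lem:restrict}
Let $y\in\BV$ be nonzero. Then $\Int_S(y)=\chi(S,\CO_S)-\chi(S,\CJ_{\bar y})$ if $y\in\Lambda^\vee$, and $\Int_S(y)=0$ otherwise.
\end{lemma}

\begin{proof}
We have $\Int_S(y)=\chi(S,\CO_S)-\chi(S,\CI_y|_S)$. Let $Z=\CZ(y)\cap S$. If $y\notin\Lambda^\vee$, then $Z$ is empty.

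Let $y\in\Lambda^\vee$. We claim that $Z=Z_{\bar y}$ as schemes. They have the same points, by Lemma \ref{lem:points}(ii). Let $I$ and $I'$ be their ideals in $\CO_S$, and let $Z'\subset S$ be defined by $I^2$. On $Z'$, Lemma \ref{lem:obs}(ii) gives $\gamma(\tilde y)=\sum_i(y,x_i)\bar x_i'=\bar y$. Since $\gamma$ identifies $\CL$ with $\CA/\CB$, Lemma \ref{lem:obs}(i) gives $Z_{\bar y}\cap Z'=Z$. That is, $I'+I^2=I$, and Nakayama's lemma proves the claim.

If $Z\ne S$, then $\CI_y|_S\simeq I$, because $S$ is integral. If $Z=S$, then $\CI_y|_S\simeq\CL^{-1}|_S$, by Corollary \ref{cor:conormal}. In both cases $\CI_y|_S\simeq\CJ_{\bar y}$.
\end{proof}

\subsection{The vertical relation}
Fix $x\in\BV$ with $(x,x)\ne0$ and $\val(x)\ge1$, and a Haar measure on the hyperplane $x^\perp$. For a function $f$ on $\BV\setminus x^\perp$, put
\[
\Delta(f)=\int_{x^\perp}f(u+x)\,du-\int_{x^\perp}f(u+\varpi^{-1}x)\,du .
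\]
We only use this when both integrands are locally constant with compact support.

\begin{theorem}\label{thm:vertical}
For every vertex lattice $\Lambda$ and every integral closed subscheme $S\subset\CZ(\Lambda)$, we have $\Delta(\Int_S)=0$.
\end{theorem}

\begin{proof}
Let $e=x/(x,x)$. The two integrals are taken over the affine hyperplanes $(y,e)=1$ and $(y,e)=\varpi^{-1}$. By Lemma \ref{lem:restrict}, the function $\Int_S$ is $\Lambda$-invariant and supported on $\Lambda^\vee$.

Suppose that $e\notin\Lambda^\vee$. Then $(\Lambda,e)\supset\varpi^{-1}O_F$. So translation by an element of $\Lambda$ carries one hyperplane to the other, and the integrals agree.

Suppose that $e\in\Lambda^\vee$. Then $\val(e)\ge-1$, so $\val(x)=1$ and $x\in\varpi\Lambda^\vee\subset\Lambda$. Define $\ell:V\to k_F$ by $\ell(\bar y)=\varpi(y,e)\bmod\varpi$. Since $(\Lambda,e)=O_F$, the parts of the two hyperplanes inside $\Lambda^\vee$ map onto $\ell^{-1}(0)$ and $\ell^{-1}(1)$, with fibers that are cosets of $\Lambda\cap x^\perp$. These two subsets of $V$ have the same size, so
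\[
\Delta(\Int_S)=\vol(\Lambda\cap x^\perp)\Bigl(\sum_{\ell(v)=1}\chi(S,\CJ_v)-\sum_{\ell(v)=0}\chi(S,\CJ_v)\Bigr).
\]
If $\ell$ vanished on the fiber of $\CA$ at some $z\in S(\bar k)$, we would have $(A,e)\subset W$, and so $z\in\CZ(e)$ by Lemma \ref{lem:points}(ii). This is impossible, since $\val(e)<0$. So Lemma \ref{lem:lang} applies, and $\Delta(\Int_S)=0$.
\end{proof}

\begin{remark}\label{rem:mod}
In the second case $\Delta(\mathbf 1_\Lambda)\ne0$, so translation invariance alone cannot give the theorem. Note also that $S$ may have any dimension. This is why we need no filtration on the $K$-theory of $\CN$.
\end{remark}

\section{The recursion: the geometric side}\label{s:geo}

\subsection{Primitive intersection numbers}
We keep $x$ and $\Delta$ as above.

\begin{proposition}\label{prop:geo}
Let $M$ be an integral lattice of full rank in $x^\perp$ with $t(M)\ge2$. Then \eqref{eq:rec} holds for $\phi=\Pint$.
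\end{proposition}

\begin{proof}
For any integral lattice $M$ of full rank in $x^\perp$, let $\Sigma(M)$ be the left side of \eqref{eq:rec} for $\phi=\Pint$, and put $f_M(y)=\Int(M+\pair y)$. We compute $\Delta(f_M)$ in two ways.

By \eqref{eq:Pint}, we have $f_M=\sum_{L\supset M}\Pint(L)\mathbf 1_L$, the sum being over integral lattices of rank $n$. Only finitely many of these meet the two hyperplanes of integration, since their projections to $x^\perp$ lie in $M^\vee$. We have $\Delta(\mathbf 1_L)=\vol(L\cap x^\perp)$ if the projection of $L$ to $Fx$ is $\pair x$, and $\Delta(\mathbf 1_L)=0$ otherwise. The lattices with projection $\pair x$ and $L\cap x^\perp=M'$ are the $M'+\pair{u+x}$ with $u\in x^\perp/M'$. Therefore
\[
\Delta(f_M)=\sum_{M'\supseteq M}\vol(M')\,\Sigma(M'),
\]
where $M'$ runs over the finitely many integral lattices in $x^\perp$ containing $M$.

On the other hand, each term in Corollary \ref{cor:decomp} is $M$-invariant by Lemma \ref{lem:inv}, and vanishes unless $(y,M)\subset O_F$. So we may apply $\Delta$ term by term. By Theorem \ref{thm:vertical} only the horizontal terms remain, and
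\[
\Delta(f_M)=\sum_{M'\supseteq M}\ \sum_{\xi:\,M_\xi=M'}\Delta(\Int_\xi).
\]
The inner sum depends only on $M'$. Comparing the two formulas by descending induction on $M$ gives
\[
\vol(M)\,\Sigma(M)=\sum_{\xi:\,M_\xi=M}\Delta(\Int_\xi).
\]
If $t(M)\ge2$, the last sum is empty by Lemma \ref{lem:generic}.
\end{proof}

\section{The recursion: the analytic side}\label{s:ana}

\subsection{A Gauss sum}
Let $\psi$ be an additive character of $F_0$ with conductor $O_{F_0}$. Give $O_F$ and $O_{F_0}$ volume one. For $c\in F_0$ of valuation $-j\le0$, we have
\begin{equation}\label{eq:gauss}
\int_{O_F}\psi(c\Nm z)\,dz=(-q)^{-j}.
\end{equation}
This is clear for $j=0$. The norm is surjective on units, so the units contribute $-(q+1)/q^2$ if $j=1$, and $0$ if $j\ge2$. The nonunits contribute $q^{-2}$ times the integral for $\varpi^2c$. Now \eqref{eq:gauss} follows by induction.

\begin{proposition}\label{prop:ana}
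Let $n\ge3$, and let $M$ be a lattice of full rank in $x^\perp$ with $(M,M)\subset\varpi O_F$. Then \eqref{eq:rec} holds for $\phi=\wt$.
\end{proposition}

\begin{proof}
Put $r=n-1$ and $\alpha=(-q)^{r-1}$. The lattice $L_u=M+\pair{u+x}$ is integral if and only if $u\in M^\vee$ and $\val(u)\ge0$. Its Gram matrix modulo $\varpi$ then vanishes outside the last row and column. With $C=\prod_{i=1}^{r-2}(1-(-q)^i)$, there are three cases:
\[
\begin{array}{l|c|c}
& t(L_u)&\wt(L_u)/C\\\hline
u\notin\varpi M^\vee& r-1&1\\
u\in\varpi M^\vee,\ \val(u)=0& r&1-\alpha\\
u\in\varpi M^\vee,\ \val(u)\ge1& r+1&(1-\alpha)(1+q\alpha)
\end{array}
\]
Let $\nu_j$ be the volume of $\{u\in M^\vee:\val(u)\ge-j\}$. The three cases together have volume $\nu_0$, the last two have volume $q^{-2r}\nu_2$, and the last has volume $q^{-2r}\nu_1$. So the left side of \eqref{eq:rec}, multiplied by $\vol(M)/C$, is
\begin{equation}\label{eq:nu}
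\nu_0-\alpha q^{-2r}\nu_2+q\alpha(1-\alpha)q^{-2r}\nu_1=(\nu_0-q^{-1}\nu_1)-(-q)^{-r}(\nu_1-q^{-1}\nu_2).
\end{equation}

By orthogonality of characters, $\nu_j=\int_{O_{F_0}}\int_{M^\vee}\psi(b\varpi^j(u,u))\,du\,db$, and the nonunits $b$ contribute $q^{-1}\nu_{j+1}$. The lattice $M^\vee$ has an orthogonal basis with valuations $-a_1,\dots,-a_r$, where all $a_i\ge1$. For $j=0,1$, formula \eqref{eq:gauss} therefore gives
\[
\nu_j-q^{-1}\nu_{j+1}=(1-q^{-1})\vol(M^\vee)\prod_{i=1}^r(-q)^{j-a_i}.
\]
Hence \eqref{eq:nu} vanishes.
\end{proof}

\section{The proof of the main theorem}\label{s:proof}

By \eqref{eq:Pint} and Proposition \ref{prop:CY}, Theorem \ref{thm:main} in rank $n$ is equivalent to the equality $\Pint(L)=\wt(L)$ for all integral $L\subset\BV_n$ of full rank. Let $e_1,\dots,e_n$ be an orthogonal basis of $L$, with valuations $a_1\le\dots\le a_n$. We argue by induction on $n$, and for fixed $n$ by induction on $\val(L)-a_n$.

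Proposition \ref{prop:base} settles $n\le2$. If $n\ge3$ and $a_1=0$, then \eqref{eq:cancel} reduces the rank. So let $n\ge3$ and $a_1\ge1$, and put
\[
M=\pair{e_1,\dots,e_{n-1}},\qquad x=e_n,\qquad L_u=M+\pair{u+x}.
\]
Propositions \ref{prop:geo} and \ref{prop:ana} give
\[
\sum_{u\in M_F/M}\bigl(\Pint(L_u)-\wt(L_u)\bigr)=0 .
\]

Let $u\notin M$ be such that $L_u$ is integral. Then $\val(L_u)=\val(L)$. The vector $\varpi^{-a_n}x$ lies in $L_u^\vee$, while $x\notin L_u$. So $\varpi^{a_n}$ does not kill $L_u^\vee/L_u$, and the largest fundamental invariant of $L_u$ exceeds $a_n$. By induction, the term indexed by $u$ vanishes. The only remaining term is the one for $u=0$, and so $\Pint(L)=\wt(L)$. This proves Theorem \ref{thm:main}. \qed

\begin{thebibliography}{HLSY23}

\bibitem[ACZ16]{ACZ} T. Ahsendorf, C. Cheng and T. Zink, \emph{$\mathcal O$-displays and $\pi$-divisible formal $\mathcal O$-modules}, J. Algebra 457 (2016), 129--193.

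\bibitem[CHZ23]{CHZ} S. Cho, Q. He and Z. Zhang, \emph{On the Kudla--Rapoport conjecture for unitary Shimura varieties with maximal parahoric level structure at unramified primes}, arXiv:2312.16906.

\bibitem[CY20]{CY} S. Cho and T. Yamauchi, \emph{A reformulation of the Siegel series and intersection numbers}, Math. Ann. 377 (2020), 1757--1826.

\bibitem[Fal02]{Fal} G. Faltings, \emph{Group schemes with strict $\mathcal O$-action}, Mosc. Math. J. 2 (2002), 249--279.

\bibitem[FYZ23]{FYZ2} T. Feng, Z. Yun and W. Zhang, \emph{Modularity of higher theta series I: cohomology of the generic fiber}, preprint, 2023.

\bibitem[FYZ24]{FYZ1} T. Feng, Z. Yun and W. Zhang, \emph{Higher Siegel--Weil formula for unitary groups: the non-singular terms}, Invent. Math. 235 (2024), 569--668.

\bibitem[Gro86]{Gro} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986), 321--326.

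\bibitem[HLSY23]{HLSY} Q. He, C. Li, Y. Shi and T. Yang, \emph{A proof of the Kudla--Rapoport conjecture for Kr\"amer models}, Invent. Math. 234 (2023), 721--817.

\bibitem[HZ26]{HZ} Q. He and B. Zhu, \emph{Kudla--Rapoport conjecture for the product of Drinfeld spaces}, arXiv:2612.03101.

\bibitem[How19]{How} B. Howard, \emph{Linear invariance of intersections on unitary Rapoport--Zink spaces}, Forum Math. 31 (2019), 1265--1281.

\bibitem[Kit83]{Kit} Y. Kitaoka, \emph{A note on local densities of quadratic forms}, Nagoya Math. J. 92 (1983), 145--152.

\bibitem[Kud97]{Kud} S. Kudla, \emph{Central derivatives of Eisenstein series and height pairings}, Ann. of Math. 146 (1997), 545--646.

\bibitem[KR11]{KR1} S. Kudla and M. Rapoport, \emph{Special cycles on unitary Shimura varieties I. Unramified local theory}, Invent. Math. 184 (2011), 629--682.

\bibitem[KR14]{KR2} S. Kudla and M. Rapoport, \emph{Special cycles on unitary Shimura varieties II: Global theory}, J. Reine Angew. Math. 697 (2014), 91--157.

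\bibitem[LL22]{LL} C. Li and Y. Liu, \emph{Chow groups and $L$-derivatives of automorphic motives for unitary groups, II}, Forum Math. Pi 10 (2022), e5.

\bibitem[LZ22a]{LZ} C. Li and W. Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022), 705--797.

\bibitem[LZ22b]{LZ2} C. Li and W. Zhang, \emph{On the arithmetic Siegel--Weil formula for GSpin Shimura varieties}, Invent. Math. 228 (2022), 1353--1460.

\bibitem[Luo25]{Luo} Y. Luo, \emph{Kudla--Rapoport conjecture for unramified maximal parahoric level}, arXiv:2504.18528.

\bibitem[Mes72]{Mes} W. Messing, \emph{The crystals associated to Barsotti--Tate groups}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[Mih22]{Mih} A. Mihatsch, \emph{Relative unitary RZ-spaces and the arithmetic fundamental lemma}, J. Inst. Math. Jussieu 21 (2022), 241--301.

\bibitem[OZ02]{OZ} F. Oort and T. Zink, \emph{Families of $p$-divisible groups with constant Newton polygon}, Doc. Math. 7 (2002), 183--201.

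\bibitem[Qui73]{Qui} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973, 85--147.

\bibitem[RZ96]{RZ} M. Rapoport and T. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton Univ. Press, 1996.

\bibitem[Ter13]{Ter} U. Terstiege, \emph{Intersections of special cycles on the Shimura variety for $\mathrm{GU}(1,2)$}, J. Reine Angew. Math. 684 (2013), 113--164.

\bibitem[Vol10]{Vol} I. Vollaard, \emph{The supersingular locus of the Shimura variety for $\mathrm{GU}(1,s)$}, Canad. J. Math. 62 (2010), 668--720.

\end{thebibliography}

\end{document}
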